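\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\qform}[1]{{\left\langle{#1}\right\rangle}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ord}{Ord}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\title[Totaro's question for split groups]{Splitting fields of
  quadratic forms and Totaro's question for split groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Totaro's question on zero-cycles has a negative answer
for split simple groups, even over rational function fields over
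$\CC$. For every $n\geq11$ we construct a torsor under the split group
$\SO_n$ that has a zero-cycle of degree~$4$ and no closed point of
degree less than~$8$. We also construct torsors under split spin groups
that have a zero-cycle of degree~$4$ and whose closed points all have
degree larger than a prescribed bound.
\end{abstract}

\maketitle

Let $G$ be a smooth connected linear algebraic group over a field $F$
and let $X$ be a $G$-torsor. The degrees of the zero-cycles on $X$ are
the multiples of the greatest common divisor of the degrees of the
finite extensions of $F$ that trivialize $X$. For $G=\PGL_n$ this
greatest common divisor is the index of a central simple algebra, and
it is the degree of a splitting field. In his study of the splitting
fields of torsors under split simple groups, Totaro
\cite[Question~0.2]{Tot} raised a question on homogeneous varieties,
which for torsors reads as follows: \emph{if $X$ has a zero-cycle of
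degree $d>0$, does it have a closed \'etale point of degree
dividing~$d$?} The case $d=1$ goes back to Serre \cite[\S2.4]{Serre}.

The answer is positive for various groups of type $\mathsf{G}_2$,
$\mathsf{F}_4$ and $\mathsf{E}_6$, by Garibaldi and Hoffmann
\cite{GH}, and for simply connected groups of low rank, by Black and
Parimala \cite{BP}. Gordon-Sarney and Suresh \cite{GS} found
counterexamples, with groups that are not split. For split groups the
question has, to our knowledge, remained open. Ofek, Reichstein and
Scavia \cite{ORS} recently answered it positively for complex groups
over the fields $\CC((t_1))\cdots((t_r))$. The purpose of this paper
is to give a negative answer for split simple groups, over rational
function fields over $\CC$. We obtain counterexamples with $d=4$ for
$\SO_n$ when $n\geq11$ and for $\Spin_n$ when $n\geq17$, see
Corollary~\ref{torsor.cor}. Moreover, when $n$ is allowed to grow, the
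existence of a zero-cycle of degree~$4$ gives no bound at all on the
least degree of a closed point, see Corollary~\ref{large.cor}.

We use residue forms, as Qu\'eguiner-Mathieu and Tignol do for
their example in \cite[Th.~5.2]{QT}. They consider a quadratic form
whose summands are multiplied by distinct monomials, and use Springer's
theorem over iterated Laurent series to convert the existence of a
subobject into a coincidence among the residue forms. They then reach
large degrees by adjoining further indeterminates, see \cite[\S7]{QT}.
For a splitting field, the coincidence is recorded by a subspace of the
group of monomials modulo squares, as in the work of Tignol and Amitsur
on division algebras \cite{TA}. In view of \cite{ORS}, a single field
of Laurent series over $\CC$ cannot produce a counterexample. We
therefore take residues for \emph{all} the orderings of the monomials.
The subspace attached to a splitting field changes little when the
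ordering changes little, and it is compatible with a permutation of the
indeterminates of odd prime order. We choose the forms so that these
two properties conflict.

The problem is translated into the language of quadratic forms in
\S\ref{prelim.sec}. In \S\ref{low.sec} we check by triality that forms
of dimension at most~$8$ give no counterexample. The dependence of the
residues on the ordering is studied in \S\ref{monomial.sec}; the
outcome, Proposition~\ref{chamber.prop}, is an elementary instance of
the polyhedral behaviour of valuations discovered by Bieri and Groves
\cite{BG}. The examples of dimension $12$ and $18$ are given in
\S\ref{twelve.sec}. They also yield two biquaternion algebras that have
no common maximal subfield but acquire one over an extension of
degree~$5$, see Corollary~\ref{biquat.cor}. In \S\ref{large.sec} we
combine Proposition~\ref{chamber.prop} with Dold's version of the
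Borsuk--Ulam theorem to obtain unbounded degrees. We leave aside the
forms of dimension $9$ and $10$, the zero-cycles of degree less
than~$4$, and the exceptional groups.

\section{Conventions and first reductions}
\label{prelim.sec}

All fields have characteristic different from $2$ and all quadratic
forms are nonsingular. Our general references are \cite{Lam} for
quadratic forms, \cite{KMRT} for involutions and Galois cohomology, and
\cite{EP} for valuations. The symbols $\SO_n$ and $\Spin_n$ always
denote split groups.

A quadratic form $q$ over $F$ is \emph{split} if its anisotropic kernel
has dimension at most~$1$. A \emph{splitting field} of $q$ is a finite
extension $E/F$ such that $q_E$ is split. We put
\[
d(q)=\gcd\,[E:F]\qquad\text{and}\qquad m(q)=\min\,[E:F],
\]
where $E$ runs over the splitting fields of $q$. Since $q$ can be split
by adjoining square roots, $d(q)$ is a power of $2$.

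\begin{prop}
  \label{torsor.prop}
  Assume $-1$ is a square in $F$, and let $q$ be a form of dimension
  $n\geq5$ and determinant $1$ over $F$. Let $G$ be a central quotient
  of $\SO_n$ or, if the Hasse invariant of $q$ is trivial, of
  $\Spin_n$. There is a $G$-torsor $X$ such that for every field
  extension $E/F$ we have $X(E)\neq\varnothing$ if and only if $q_E$ is
  split. In particular, $X$ has a zero-cycle of degree $d(q)$, and the
  least degree of a closed point of $X$ is $m(q)$.
\end{prop}

\begin{proof}
  The form $\qform{1,\ldots,1}$ is split, so $q$ defines a class in
  $H^1(F,\SO_n)$. This class lifts to $H^1(F,\Spin_n)$ if the Hasse
  invariant is trivial, see \cite[\S31]{KMRT}. Let $X$ be the induced
  $G$-torsor. The twist of $G$ by $X$ is a central quotient of
  $\Spin(q)$, hence it is split over $E$ if and only if $q_E$ is split.
  This is the case if $X(E)\neq\varnothing$. Conversely, if the twisted
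  group is split over $E$, then it has a Borel subgroup over $E$, so
  $X_E$ is induced from a torsor under a Borel subgroup of $G$. Such a
  torsor is trivial by Hilbert's Theorem~90, because $G$ is split.
\end{proof}

The next observation lets us restrict attention to forms of even
dimension.

\begin{lem}
  \label{dim.lem}
  Assume $-1$ is a square in $F$, and let $q=\qform{1}\perp q'$ be a
  form of even dimension and determinant $1$. For every $j\geq0$, the
  form $q'\perp j\qform{1}$ has the same determinant, the same Hasse
  invariant and the same splitting fields as $q$.
\end{lem}

\begin{proof}
  The assertions on the invariants are clear. Since $\qform{1,1}$ is
  hyperbolic, it suffices to compare the splitting fields of $q$ and
  $q'$. If $q_E$ is hyperbolic, then $q'_E$ is Witt-equivalent to
  $\qform{-1}$. If $q'_E$ is split, then $q_E$ is Witt-equivalent to a
  binary form of determinant $1$, which is hyperbolic.
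\end{proof}

From the theory of residue forms we only need the following part of
Springer's theorem, which holds for valuations of any rank.

\begin{lem}
  \label{springer.lem}
  Let $v$ be a valuation on a field $K$, with value group $\Gamma$. If
  $\qform{a_1,\ldots,a_n}$ is hyperbolic, then every coset of $2\Gamma$
  contains $v(a_i)$ for an even number of indices $i$.
\end{lem}

\begin{proof}
  We claim that mapping $\qform{a}$ to the basis element $v(a)+2\Gamma$
  defines an additive map from the Witt group of $K$ to the group
  algebra $\FF_2[\Gamma/2\Gamma]$. The Witt group is defined by the
  relations $\qform{ab^2}=\qform{a}$, $\qform{a}+\qform{-a}=0$ and
  \[
  \qform{a}+\qform{b}=\qform{a+b}+\qform{ab(a+b)}\qquad(a+b\neq0).
  \]
  The first two are clearly respected. In the third, both sides are
  mapped to $0$ if $v(a)=v(b)$, and the two sides agree term by term if
  $v(a)<v(b)$.
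\end{proof}

\section{Forms of dimension at most 8}
\label{low.sec}

In low dimensions the splitting fields are governed by the Clifford
algebra. The following statement is probably known to specialists. We
include it for comparison with the examples of \S\ref{twelve.sec}.

\begin{prop}
  If $\dim q\leq8$, then $m(q)=d(q)$.
\end{prop}

\begin{proof}
  If $\dim q$ is odd, we may add a $1$-dimensional form to make the
  discriminant trivial; this does not change the splitting fields. If
  $\dim q$ is even and the discriminant defines a quadratic field
  extension $Z/F$, then every splitting field contains a copy of $Z$,
  so $d(q)=2d(q_Z)$ and $m(q)=2m(q_Z)$. We may thus assume $q$ has even
  dimension and trivial discriminant.

  Let $D$ be the division algebra Brauer-equivalent to the Clifford
  algebra of $q$. Every splitting field of $q$ splits $D$, hence
  $\deg D$ divides $d(q)$. If $\dim q\leq6$, every maximal subfield of
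  $D$ splits $q$ by the Arason--Pfister Hauptsatz, and we are done.

  Suppose $\dim q=8$, and let $(A,\sigma)$ be a component of the even
  Clifford algebra with its canonical orthogonal involution. By
  \cite[Prop.~5.1]{QT}, over every extension of $F$ the involution
  $\sigma$ is isotropic if and only if $q$ is isotropic, and $A$ is
  split if and only if $q$ is similar to a Pfister form. If $D=F$ and
  $q$ is not hyperbolic, it follows that $q$ is split by a quadratic
  extension. It is not split by an extension of odd degree, so
  $m(q)=d(q)=2$.

  If $D\neq F$, write $A=M_r(D)$ in such a way that $\sigma$ is adjoint
  to a diagonal hermitian form. Then $\sigma$ restricts to an
  involution on the copy of $D$ in the upper left corner, which
  contains a skew-symmetric element $z\neq0$. Let $E$ be a maximal
  subfield of $D$ containing $z$. The algebra $A_E$ is split, and $z$
  is a skew-adjoint operator with a nonzero eigenvalue in $E$. A
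  corresponding eigenvector is isotropic. Therefore $q_E$ is isotropic
  and similar to a Pfister form, hence hyperbolic.
\end{proof}

\section{Monomial forms}
\label{monomial.sec}

From now on, $k$ is a field in which $-1$ is a square, and $C$ is a
group of odd prime order $p$ acting nontrivially by permutations on a
finite set of indeterminates $x_1$, \ldots, $x_\ell$. We set
\[
L=k(x_1,\ldots,x_\ell),\qquad F=L^C,\qquad \Lambda=\ZZ^\ell,\qquad
V=\Lambda/2\Lambda.
\]
If $k=\CC$, then $F$ is purely transcendental over $\CC$, by Fischer's
theorem on linear actions of finite abelian groups. We regard $\Lambda$
as the group of exponents of the Laurent monomials, and write $x^u$ for
the square-free monomial whose exponent represents $u\in V$. The group
$C$ acts on $\Lambda$ and on $V$, and $\gamma(x^u)=x^{\gamma u}$ for
$\gamma\in C$.

Let $S\subset V$ be a $C$-stable subset of even cardinality. To a fixed
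point $s\in S$ we attach the form $\qform{x^s}$ over $F$. To an orbit
$Cs\subset S$ with $p$ elements we attach the scaled trace form
$\Tr_{L/F}\qform{x^s}$, that is, $y\mapsto\Tr_{L/F}(x^sy^2)$. Let $q_S$
be the orthogonal sum of these forms. It is a form over $F$, and
\begin{equation}
  \label{qS.eq}
  (q_S)_L\simeq\qform{x^s\mid s\in S}.
\end{equation}

We say that a subspace $W\subset V$ \emph{splits} a finite family of
elements of $V$ if every coset of $W$ contains an even number of terms
of the family. Every subspace containing $W$ then has the same
property.

\subsection{Residues}
By an \emph{ordering} of $\Lambda$ we mean a total ordering compatible
with addition. An ordering $\prec$ defines a valuation
$v_\prec\colon L^\times\to\Lambda$, which maps a polynomial to its
least exponent. For a lexicographic ordering, it is the valuation
induced by a field of iterated Laurent series. Likewise, each
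$w\in\Hom(\Lambda,\RR)$ defines a valuation $v_w$ on $L$, which maps a
polynomial to the minimum of $w$ on its exponents. The entries in
\eqref{qS.eq} have distinct values modulo $2\Lambda$ under $v_\prec$,
so $q_S$ is anisotropic over $L$.

Let $E/F$ be a finite extension. The algebra $E\otimes_FL$ is a product
of fields. By an \emph{extension to $E\otimes_FL$} of a valuation $v$
on $L$, we mean an extension $v'$ of $v$ to one of these fields. If
$\Gamma'$ is the value group of $v'$, we define subspaces of $V$ by
\[
W(v')=\{u\in V\mid v(x^u)\in2\Gamma'\}\qquad\text{and}\qquad
W_E(v)=\sum_{v'}W(v'),
\]
the sum being taken over all the extensions of $v$ to $E\otimes_FL$.

\begin{lem}
  \label{residue.lem}
  Let $v$ be one of the valuations $v_\prec$, $v_w$, with value group
  $\Gamma$, and let $r$ be the rank of the kernel of the natural map
  $\Lambda\to\Gamma$.
  \begin{enumerate}
  \item[(1)]
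  We have $\dim W_E(v)\leq r+\frac12[E:F]$.
  \item[(2)]
  If $E$ splits $q_S$, then each $W(v')$ splits $S$, hence so does
  $W_E(v)$.
  \item[(3)]
  If the least dimension of a subspace splitting $S$ is $2$, then
  $d(q_S)=4$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Put $e(v')=(\Gamma':\Gamma)$. The degree $[E:F]$ is the sum over the
  extensions $v'$ of the degrees of the corresponding extensions of
  henselizations, and by Ostrowski's lemma the term for $v'$ is a
  multiple of $e(v')$.

  (1) The map $V\to\Gamma/2\Gamma$ is onto, with kernel of dimension
  $r$. The space $W(v')$ is the inverse image of
  $(\Gamma\cap2\Gamma')/2\Gamma$, which is isomorphic to the
  $2$-torsion subgroup of $\Gamma'/\Gamma$. If this group has dimension
  $a(v')$, then $2^{a(v')}$ divides $e(v')$, so
  $a(v')\leq\frac12e(v')$. Summing over $v'$ gives (1).

  (2) Apply Lemma~\ref{springer.lem} to $v'$ and to the form
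  \eqref{qS.eq}.

  (3) If a $2$-dimensional subspace $W$ splits $S$, then over the field
  $L(\sqrt{x^u}\mid u\in W)$ the form $q_S$ is a sum of forms
  $\qform{a,a}$, which are hyperbolic. This field has degree $4p$ over
  $F$, so $d(q_S)$ divides $4$. On the other hand, let $E$ be any
  splitting field and take $v=v_\prec$. By (2) we have
  $a(v')=\dim W(v')\geq2$ for all $v'$. Thus $4$ divides every $e(v')$,
  hence also $[E:F]$.
\end{proof}

The first two invariants of $q_S$ can be computed from $S$. Let $T$ be
a finite family in an $\FF_2$-vector space, with an even number of
terms and with sum $0$. Define a bilinear form on the dual space by
\[
b_T(\alpha,\beta)=\sum_{s\in T}\alpha(s)\beta(s).
\]

\begin{lem}
  \label{bilin.lem}
  \begin{enumerate}
  \item[(1)]
  The form $b_T$ does not change when $T$ is translated.
  \item[(2)]
  If $W$ splits $T$, then $b_T$ vanishes on the annihilator $W^\perp$
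  of $W$.
  \item[(3)]
  If $S$ has sum $0$, then $q_S$ has determinant $1$. If moreover
  $b_S=0$, then the Hasse invariant of $q_S$ is trivial.
  \end{enumerate}
\end{lem}

\begin{proof}
  For (1), expand $\sum\alpha(s+u)\beta(s+u)$. For (2), note that the
  elements of $W^\perp$ are constant on the cosets of $W$. Since
  $[L:F]$ is odd, it suffices to prove (3) over $L$, where the
  assertion on the determinant is clear. Let $\alpha_1$, \ldots,
  $\alpha_\ell$ be the coordinates on $V$. The symbols $(x_i,x_i)$ are
  trivial because $-1$ is a square. When the Hasse invariant of
  \eqref{qS.eq} is expanded, the symbol $(x_i,x_j)$ with $i<j$ gets the
  coefficient
  \[
  \sum_{s\neq s'}\alpha_i(s)\alpha_j(s')=b_S(\alpha_i,\alpha_j)\in\FF_2.
  \qedhere
  \]
\end{proof}

\subsection{Change of ordering}
A finite subset $H\subset\Lambda\setminus\{0\}$ defines an arrangement
of hyperplanes in $\Hom(\Lambda,\RR)$. Its \emph{faces} are the
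nonempty sets obtained by prescribing the sign ($+$, $-$ or $0$) of
$w(h)$ for every $h\in H$. The faces of codimension $0$ are the
\emph{chambers}. For faces $\tau$ and $\sigma$ we write
$\tau\leq\sigma$ if $\tau$ lies in the closure of $\sigma$. If $H$ is
$C$-stable, then $C$ acts on the set of faces.

\begin{prop}
  \label{chamber.prop}
  Let $N$ be a positive integer, and suppose $q_S$ has a splitting
  field $E$ with $[E:F]\leq2N$. There is a finite $C$-stable subset
  $H\subset\Lambda\setminus\{0\}$, and for each chamber $\sigma$ a
  subspace $W_\sigma\subset V$, with the following properties:
  \begin{enumerate}
  \item[(a)]
  $W_\sigma$ splits $S$;
  \item[(b)]
  $W_{\gamma\sigma}=\gamma W_\sigma$ for all $\gamma\in C$;
  \item[(c)]
  for every face $\tau$ of codimension $r$, the sum of the spaces
  $W_\sigma$ over the chambers $\sigma\geq\tau$ has dimension at most
  $N+r$.
  \end{enumerate}
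  In particular, $\dim W_\sigma\leq N$ for every chamber $\sigma$.
\end{prop}

\begin{proof}
  The set $\Ord$ of orderings of $\Lambda$ is a closed subset of
  $\{+,-\}^{\Lambda\setminus\{0\}}$, so it is compact. We first show
  that every ordering $\prec$ has a neighbourhood in which
  \begin{equation}
    \label{semicont.eq}
    W_E(v_\prec)\subset W_E(v_{\prec'}).
  \end{equation}
  Let $v'$ be an extension of $v_\prec$ to a factor $E'$ of
  $E\otimes_FL$, and let $u\in W(v')$. Choose $y\in E'^\times$ such
  that $z=x^uy^{-2}$ satisfies $v'(z)=0$. Let $\sum a_iX^i$ be the
  minimal polynomial of $z$ over $L$, scaled so that the $a_i$ lie in
  $k[x_1,\ldots,x_\ell]$. By the theory of the Newton polygon, a
  valuation $v$ on $L$ has an extension to $E'$ for which $z$ is a unit
  if and only if $\min_iv(a_i)$ is attained for at least two indices.
  This condition holds for $v_\prec$. It therefore holds for
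  $v_{\prec'}$ whenever $\prec'$ agrees with $\prec$ on the finite set
  of exponents occurring in the $a_i$, and then
  $u\in W_E(v_{\prec'})$. Since there are only finitely many pairs
  $(v',u)$, we obtain \eqref{semicont.eq}.

  Each of these neighbourhoods is defined by the signs of finitely many
  elements of $\Lambda$, and finitely many of them cover $\Ord$. Let
  $H$ be a finite $C$-stable subset of $\Lambda\setminus\{0\}$
  containing all the elements involved, as well as a basis of
  $\Lambda$. For a chamber $\sigma$, let $\Ord_\sigma$ be the set of
  orderings for which every $h\in H$ has the same sign as on $\sigma$.
  This set is not empty, because $\sigma$ contains linear forms that
  are injective on $\Lambda$. Define
  \[
  W_\sigma=\bigcap_{\prec\,\in\Ord_\sigma}W_E(v_\prec).
  \]
  By the choice of $H$, the set $\Ord_\sigma$ is contained in one of
  the neighbourhoods. Hence $W_\sigma$ contains $W_E(v_\prec)$ for some
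  ordering $\prec$, and (a) follows from Lemma~\ref{residue.lem}(2).
  The automorphism $1\otimes\gamma$ of $E\otimes_FL$ carries the
  extensions of $v_\prec$ to the extensions of $v_{\gamma(\prec)}$, so
  $W_E(v_{\gamma(\prec)})=\gamma W_E(v_\prec)$. This proves (b).

  Now let $\tau$ be a face of codimension $r$. It is open in a subspace
  defined over $\QQ$, so we can choose $w\in\tau$ whose kernel in
  $\Lambda$ has rank exactly $r$. By Lemma~\ref{residue.lem}(1) we have
  $\dim W_E(v_w)\leq N+r$. To prove (c), it suffices to show that
  $W_\sigma\subset W_E(v_w)$ for every chamber $\sigma\geq\tau$.

  Choose $w_1\in\sigma$ injective on $\Lambda$, and let $\prec$ be the
  ordering that compares elements first by $w$ and then by $w_1$. For
  $h\in H$, the number $w(h)$ is zero or has the sign of $w_1(h)$.
  Therefore $\prec$ lies in $\Ord_\sigma$. The value group of an
  extension $v'$ of $v_\prec$ is a subgroup of the ordered group
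  $\Lambda\otimes\QQ$, on which $w$ is a weakly increasing
  homomorphism. Thus $w\circ v'$ is a valuation extending $v_w$, and
  clearly $W(v')\subset W(w\circ v')$. It follows that
  $W_\sigma\subset W_E(v_\prec)\subset W_E(v_w)$.
\end{proof}

\section{Forms of dimension 12 and 18}
\label{twelve.sec}

In this section $p=5$ and $L=k(x_1,\ldots,x_5,t_1,t_2)$. A generator of
$C$ permutes $x_1$, \ldots, $x_5$ cyclically and fixes $t_1$, $t_2$.
Consider the following $6$-dimensional forms over $F$:
\begin{gather*}
\varphi_1=\qform{1}\perp\Tr_{L/F}\qform{x_1x_2},\qquad
\varphi_2=\qform{1}\perp\Tr_{L/F}\qform{x_1x_3},\\
\varphi_3=\qform{1}\perp\Tr_{L/F}\qform{x_1x_2x_3x_4}.
\end{gather*}
Our examples are
\[
q_{12}=\varphi_1\perp\qform{t_1}\varphi_2\qquad\text{and}\qquad
q_{18}=\varphi_1\perp\qform{t_1}\varphi_2\perp\qform{t_2}\varphi_3.
\]

Let $U\subset V$ be the space of exponents of the square-free monomials
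of even degree in $x_1$, \ldots, $x_5$, and let $\varepsilon_1$,
$\varepsilon_2\in V$ be the exponents of $t_1$, $t_2$. As a $C$-module,
$U$ is isomorphic to $\FF_2[X]/(X^4+X^3+X^2+X+1)$. We identify it with
$\FF_{16}$, on which $C$ acts as the group $\mu_5$ of fifth roots of
unity. Since $\FF_{16}^\times=\FF_4^\times\times\mu_5$, the three
orbits of $C$ on $U\setminus\{0\}$ are the sets $c\mu_5$ with
$c\in\FF_4^\times$. For a suitable numbering
$\FF_4^\times=\{c_1,c_2,c_3\}$ we thus have
\[
\varphi_i=q_{S_i},\qquad\text{where}\quad S_i=\{0\}\cup c_i\mu_5.
\]
The forms $q_{12}$ and $q_{18}$ correspond to the sets
\[
S'=S_1\cup(\varepsilon_1+S_2)\qquad\text{and}\qquad
S''=S_1\cup(\varepsilon_1+S_2)\cup(\varepsilon_2+S_3).
\]
The five $\FF_4$-lines in $U$ are $2$-dimensional over $\FF_2$. Any two
of them intersect in $0$, and $C$ permutes them transitively. We
identify $U$ with its dual by means of the trace
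$\tr\colon\FF_{16}\to\FF_2$.

\begin{lem}
  \label{oval.lem}
  \begin{enumerate}
  \item[(1)]
  The set $S_i$ has sum $0$, and
  $b_{S_i}(\alpha,\beta)=\tr(c_i^2\alpha\beta^4)$ for $\alpha$,
  $\beta\in\FF_{16}$. These three forms are nondegenerate and their sum
  is $0$.
  \item[(2)]
  Every $\FF_4$-line splits $S_i$, and no subspace of $U$ of dimension
  at most $1$ does.
  \item[(3)]
  A subspace of $U$ that splits $S_1$ and $S_2$ contains an
  $\FF_4$-line.
  \end{enumerate}
\end{lem}

\begin{proof}
  (1) The sum $\sum_{\zeta\in\mu_5}\zeta^j$ is $1$ if $5$ divides $j$,
  and $0$ otherwise. In particular $S_i$ has sum $0$. Moreover, $5$
  divides $2^a+2^b$ if and only if $b\equiv a+2\bmod4$. Therefore,
  \[
  b_{S_i}(\alpha,\beta)=\sum_{a,b=0}^3(\alpha c_i)^{2^a}(\beta
  c_i)^{2^b}\sum_{\zeta\in\mu_5}\zeta^{2^a+2^b}
  =\tr\bigl(\alpha c_i(\beta c_i)^4\bigr)=\tr(c_i^2\alpha\beta^4).
  \]
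  This form is nondegenerate, and $c_1^2+c_2^2+c_3^2=0$.

  (2) The cosets of $\FF_4$ are the fibres of $s\mapsto s+s^4$. This
  map takes the same value on $0$ and $c_i$, and also on $c_i\zeta$ and
  $c_i\zeta^{-1}$ for $\zeta\in\mu_5$. So $\FF_4$ splits $S_i$, and so
  do its images under $C$. The second assertion follows from
  Lemma~\ref{bilin.lem}(2), because a nondegenerate form on a space of
  dimension $4$ cannot vanish on a subspace of dimension $3$.

  (3) Suppose $W\subset U$ splits $S_1$ and $S_2$, and let $\alpha$,
  $\beta\in W^\perp$ with $\beta\neq0$. Then $\tr(c\alpha\beta^4)=0$
  for $c=c_1^2$ and $c=c_2^2$, hence for all $c\in\FF_4$. This means
  that $\alpha\beta^4\in\FF_4$. As $\beta^5\in\FF_4^\times$, we get
  $\alpha\in\beta\FF_4$. Thus $W^\perp$ is contained in an
  $\FF_4$-line. The annihilator of this line is an $\FF_4$-line
  contained in $W$.
\end{proof}

\begin{prop}
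  \label{planes.prop}
  Let $S=S'$ or $S''$. The least dimension of a subspace of $V$
  splitting $S$ is $2$. Two distinct $2$-dimensional subspaces
  splitting $S$ intersect in $0$, and none of them is $C$-stable.
\end{prop}

\begin{proof}
  The $\FF_4$-lines of $U$ split $S$ by Lemma~\ref{oval.lem}(2). Let
  $W$ be any subspace of dimension at most $2$ that splits $S$, and put
  $W_0=W\cap U$. The set $S$ is a union of two or three \emph{blocks},
  which lie in distinct cosets of $U$. Call two blocks \emph{linked} if
  they lie in the same coset of $U+W$.

  Suppose some block is not linked to any other. Then $W_0$ splits the
  corresponding set $S_i$, so $\dim W_0=2$ and $W\subset U$. It follows
  that no two blocks are linked. Hence $W$ splits $S_1$ and $S_2$, and
  it is an $\FF_4$-line by Lemma~\ref{oval.lem}(3).

  In the remaining case all the blocks are linked. Suppose first
  $S=S'$. Then $W$ contains $\varepsilon_1+u_1$ for some $u_1\in U$, so
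  $\dim W_0\leq1$. Adding this vector to the elements of the second
  block, we see that $W_0$ splits the family made of $S_1$ and
  $u_1+S_2$. By Lemma~\ref{bilin.lem}(1), the bilinear form of this
  family is $b_{S_1}+b_{S_2}=b_{S_3}$. It is nondegenerate, which
  contradicts Lemma~\ref{bilin.lem}(2). So for $S'$ only the
  $\FF_4$-lines occur, and the proposition holds.

  Suppose now $S=S''$. Then $W$ is spanned by $\varepsilon_1+u_1$ and
  $\varepsilon_2+u_2$ for some $u_1$, $u_2\in U$. In particular
  $\dim W=2$ and $W_0=0$, so $W$ meets each $\FF_4$-line in $0$. As
  before, $W_0$ splits the family made of
  \begin{equation}
    \label{three.eq}
    S_1,\qquad u_1+S_2,\qquad u_2+S_3,
  \end{equation}
  which means that each of these sets is the symmetric difference of
  the other two. By Lemma~\ref{oval.lem}(2), no $S_i$ is invariant
  under a nonzero translation. Hence each of $u_1$, $u_2$ determines
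  the other. Translating \eqref{three.eq} by $u_1$, we see that
  $u_1+u_2$ determines $u_1$ as well. Therefore, a subspace $W$ of this
  kind is determined by any one of its three nonzero vectors. Finally,
  if $W$ were $C$-stable, then $u_1$ and $u_2$ would be fixed by $C$,
  hence zero. This is impossible, since $0$ would lie in all three sets
  \eqref{three.eq}.
\end{proof}

\begin{thm}
  \label{twelve.thm}
  For $q=q_{12}$ and $q=q_{18}$ we have $d(q)=4$ and $m(q)\geq8$. Both
  forms have determinant $1$, and the Hasse invariant of $q_{18}$ is
  trivial.
\end{thm}

\begin{proof}
  The assertions on the invariants follow from Lemmas~\ref{bilin.lem}
  and \ref{oval.lem}(1). We have $d(q)=4$ by Lemma~\ref{residue.lem}(3)
  and Proposition~\ref{planes.prop}, so it remains to exclude a
  splitting field of degree $4$.

  If there is one, apply Proposition~\ref{chamber.prop} with $N=2$. The
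  subspaces $W_\sigma$ have dimension $2$. If two chambers $\sigma$,
  $\sigma'$ have a common face of codimension $1$, then
  $\dim(W_\sigma+W_{\sigma'})\leq3$, hence $W_\sigma=W_{\sigma'}$ by
  Proposition~\ref{planes.prop}. Any two chambers are joined by a
  sequence of such steps, so all the $W_\sigma$ coincide. By
  property~(b) this subspace is $C$-stable, contrary to
  Proposition~\ref{planes.prop}.
\end{proof}

Combining the theorem with Lemma~\ref{dim.lem} and
Proposition~\ref{torsor.prop}, we obtain the answer to Totaro's
question for split groups.

\begin{cor}
  \label{torsor.cor}
  Let $G$ be a central quotient of $\SO_n$ with $n\geq11$, or of
  $\Spin_n$ with $n\geq17$. There is a $G$-torsor over $F$ that has a
  zero-cycle of degree $4$ and no closed point of degree less than $8$.
  For $k=\CC$, the field $F$ is a field of rational functions in seven
  variables over $\CC$.
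\end{cor}

The theorem also has a consequence for central simple algebras.

\begin{cor}
  \label{biquat.cor}
  There are biquaternion division algebras $D_1$, $D_2$ over $F$ that
  have no common maximal subfield, whereas the division algebras
  $(D_1)_L$ and $(D_2)_L$ have one.
\end{cor}

\begin{proof}
  The form $\varphi_i$ is an Albert form of a biquaternion algebra
  $D_i$. It is anisotropic over $L$, so $(D_i)_L$ is a division
  algebra, and a field extension splits $D_i$ if and only if it splits
  $\varphi_i$; see \cite[(16.5)]{KMRT}. A common maximal subfield of
  $D_1$ and $D_2$ would therefore be a splitting field of degree $4$
  for $q_{12}$. Over $L$, both algebras are split by the quartic
  extension $L(\sqrt{x^u}\mid u\in\FF_4)$.
\end{proof}

\section{Examples of arbitrarily large splitting degree}
\label{large.sec}

Fix an integer $N\geq2$ and a prime $p>N^2$. For each $a\in C$ take two
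indeterminates $x_a$, $y_a$, and let $C$ act on the indices by
translation. Let $P_a$ be the $2$-dimensional $\FF_2$-vector space
spanned by the exponents of $x_a$ and $y_a$. For $J\subset C$ we put
$P_J=\bigoplus_{a\in J}P_a$, and we write $U=P_C$. The group $C$ acts
on the set
\[
\Theta=\prod_{a\in C}(P_a\setminus\{0\}).
\]
For $\theta\in\Theta$, let $U_\theta\subset U$ be the $p$-dimensional
subspace spanned by the components of $\theta$.

We adjoin further indeterminates $t_{\theta,j}$ for $\theta\in\Theta$
and $1\leq j\leq2N+1$, with $\gamma(t_{\theta,j})=t_{\gamma\theta,j}$.
The notation $L$, $F$, $V$ of \S\ref{monomial.sec} now refers to all
the indeterminates $x_a$, $y_a$, $t_{\theta,j}$. Denoting by
$\varepsilon_{\theta,j}\in V$ the exponent of $t_{\theta,j}$, we
consider the $C$-stable set
\[
S=\bigcup_{\theta,j}\,(\varepsilon_{\theta,j}+U_\theta).
\]
Over $L$, the form $q_S$ is thus a sum of $p$-fold Pfister forms, each
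multiplied by its own indeterminate.

For a subspace $W\subset V$ and a subset $J\subset C$, let
\[
\rho_W(J)=\dim\bigl((P_J+W)/W\bigr)=2|J|-\dim(W\cap P_J).
\]
We say $J$ is \emph{critical} for $W$ if it is minimal among the
subsets satisfying $\rho_W(J)<|J|$. A critical set is not empty, and
$\dim(W\cap P_J)>|J|$. Hence
\begin{equation}
  \label{critical.eq}
  1\leq|J|<\dim W\qquad\text{if $J$ is critical for $W$.}
\end{equation}

\begin{lem}
  \label{rado.lem}
  Each $P_a$ splits $S$. Every subspace $W$ of dimension at most $N$
  that splits $S$ has a critical set.
\end{lem}

\begin{proof}
  A subspace splits a coset of $U_\theta$ if and only if it has a
  nonzero intersection with $U_\theta$. This proves the first
  assertion.

  For the second, sort the vectors $\varepsilon_{\theta,j}$ into
  classes modulo $U+W$. These vectors are linearly independent modulo
  $U$. So if the classes with more than one element have cardinalities
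  $n_1$, $n_2$, \ldots, then $\sum(n_i-1)\leq\dim W\leq N$, and
  therefore $\sum n_i\leq2N$. For every $\theta$ we can thus find $j$
  such that $\varepsilon_{\theta,j}$ is alone in its class. Then $W$
  splits $\varepsilon_{\theta,j}+U_\theta$, so $W\cap U_\theta\neq0$.

  Consequently, one cannot choose a vector in each $P_a$ so that the
  images in $V/W$ are linearly independent. By Rado's theorem
  \cite{Rado}, such a choice is possible if and only if
  $\rho_W(J)\geq|J|$ for all $J\subset C$. Hence $W$ has a critical
  set.
\end{proof}

\begin{lem}
  \label{union.lem}
  Let $W_1$, \ldots, $W_s$ be subspaces of dimension at most $N$, not
  necessarily distinct, and let $J_i$ be a critical set for $W_i$. Put
  $W=\sum W_i$ and $J=\bigcup J_i$. Then
  \[
  \dim W\geq\Bigl(1+\frac1N\Bigr)|J|.
  \]
\end{lem}

\begin{proof}
  Let $K_0=\varnothing$, $K_i=J_1\cup\cdots\cup J_i$ and
  $n_i=|K_i|-|K_{i-1}|$. We claim that
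  \begin{equation}
    \label{step.eq}
    \rho_W(K_i)-\rho_W(K_{i-1})\leq\Bigl(1-\frac1N\Bigr)n_i.
  \end{equation}
  This is clear if $n_i=0$. Otherwise $I=J_i\cap K_{i-1}$ is a proper
  subset of $J_i$, so $\rho_{W_i}(I)\geq|I|$. The left side of
  \eqref{step.eq} is the dimension of the image of $P_{J_i}$ in
  $V/(W+P_{K_{i-1}})$. It is at most the dimension of the image of
  $P_{J_i}$ in $V/(W_i+P_I)$, which is
  \[
  \rho_{W_i}(J_i)-\rho_{W_i}(I)\leq|J_i|-1-|I|=n_i-1.
  \]
  Since $n_i\leq N$ by \eqref{critical.eq}, the claim follows. Summing
  over $i$, we obtain
  \[
  2|J|-\dim(W\cap P_J)\leq\Bigl(1-\frac1N\Bigr)|J|.\qedhere
  \]
\end{proof}

In the proof of Theorem~\ref{twelve.thm} we only crossed faces of
codimension $1$. We now need faces of higher codimension, together with
the following theorem of Dold \cite{Dold}, in the form given in
\cite[Th.~6.2.6]{Mat}: \emph{if a nontrivial finite group acts on an
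$n$-connected space $X$, and acts freely on a finite simplicial complex
$Y$ of dimension at most $n$, then there is no equivariant continuous
map $X\to Y$.}

\begin{thm}
  \label{large.thm}
  The form $q_S$ is anisotropic, with determinant $1$ and trivial Hasse
  invariant. It satisfies
  \[
  d(q_S)=4\qquad\text{and}\qquad m(q_S)>2N.
  \]
\end{thm}

\begin{proof}
  Anisotropy was observed in \S\ref{monomial.sec}. The set $S$ is a
  disjoint union of affine subspaces of dimension $p\geq3$, and a
  polynomial function of degree at most $2$ sums to $0$ over each of
  them. So Lemma~\ref{bilin.lem}(3) applies. By Lemma~\ref{rado.lem}
  and \eqref{critical.eq}, the least dimension of a subspace splitting
  $S$ is $2$, hence $d(q_S)=4$ by Lemma~\ref{residue.lem}(3).

  Suppose $m(q_S)\leq2N$, and let $H$ and the $W_\sigma$ be as in
  Proposition~\ref{chamber.prop}. For each face $\tau$, let
  $J_\tau\subset C$ be the union of all the critical sets of all the
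  $W_\sigma$ with $\sigma\geq\tau$. This set is not empty, by
  Lemma~\ref{rado.lem}. We have $J_{\gamma\tau}=\gamma J_\tau$ for
  $\gamma\in C$, and $J_\tau\subset J_{\tau'}$ if $\tau'\leq\tau$. If
  $\tau$ has codimension at most $N^2$, then Lemma~\ref{union.lem} and
  property~(c) yield
  \[
  \Bigl(1+\frac1N\Bigr)|J_\tau|\leq N+N^2,\qquad\text{that is,}\qquad
  |J_\tau|\leq N^2.
  \]

  Let $X$ be the simplicial complex of chains of faces of codimension
  at most $N^2$, and let $Y$ be the simplicial complex of chains of
  nonempty subsets of $C$ with at most $N^2$ elements. We have just
  seen that $\tau\mapsto J_\tau$ defines a $C$-equivariant simplicial
  map $X\to Y$.

  The complex $Y$ has dimension $N^2-1$. Since $N^2<p$, no vertex of
  $Y$ is fixed by a nontrivial element of $C$. The vertices of a
  simplex have distinct cardinalities, so $C$ acts freely on $Y$.

  On the other hand, the arrangement is the normal fan of the convex
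  polytope $Z=\sum_{h\in H}[-h,h]\subset\Lambda\otimes\RR$, see
  \cite[\S7.3]{Zie}. Its faces of codimension $r$ correspond to the
  faces of dimension $r$ of $Z$, and the correspondence reverses the
  order. Thus $X$ is the barycentric subdivision of the $N^2$-skeleton
  of $Z$. Since $Z$ is contractible, $X$ is $(N^2-1)$-connected. This
  contradicts Dold's theorem.
\end{proof}

Taking $k=\CC$ and applying Proposition~\ref{torsor.prop}, we conclude:

\begin{cor}
  \label{large.cor}
  For every integer $M$ there are an integer $n$, a field $F$ of
  rational functions in finitely many variables over $\CC$, and a
  $\Spin_n$-torsor over $F$ that has a zero-cycle of degree $4$ and no
  closed point of degree at most $M$.
\end{cor}

\end{document}
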